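# Critical graphs denser than Toft's, without triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct triangle-free 4-critical graphs with $(\frac1{14}-o(1))n^2$ edges and triangle-free 5-critical graphs with $(\frac17-o(1))n^2$ edges. This improves both open cases of a theorem of Pegden. It also improves Toft's constants $\frac1{16}$ and $\frac4{31}$ from 1970, which were the best known even with triangles allowed. For every prescribed odd girth we obtain the densities $\frac1{16}$ and $\frac18$, answering a question of Pegden. In the other direction, every 4-critical graph has at most $(\frac9{64}+o(1))n^2$ edges, and every triangle-free 5-critical graph has at most $(\frac{50}{217}+o(1))n^2$ edges.

## 1. Introduction

A graph is *$k$-critical* if it has chromatic number $k$ and every proper subgraph is $(k-1)$-colourable. Let $f_k(n)$ be the maximum number of edges in a $k$-critical graph on $n$ vertices.

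For odd $\ell\ge3$, let $c_{\ell,k}$ be the supremum of the numbers $c$ for which infinitely many $k$-critical graphs $G$ have more than $c|V(G)|^2$ edges and no odd cycle of length at most $\ell$. Write $c_k=c_{3,k}$.

### Previous results

Toft [10] constructed 4-critical and 5-critical graphs with asymptotic densities $\frac1{16}$ and $\frac4{31}$. Pegden [8] proved
$$c_4\ge\tfrac1{16},\qquad c_5\ge\tfrac4{31},\qquad c_k=\tfrac14\quad(k\ge6),$$
where the first bound comes from Toft's graph. For $\ell\ge5$ he proved
$$c_{\ell,4}\ge\frac1{(\ell+1)^2},\qquad c_{\ell,5}\ge\frac1{2(\ell+1)},\qquad c_{5,5}\ge\frac3{35},\qquad c_{\ell,k}=\frac14\quad(k\ge6).$$
He asked whether his bounds for $k=4,5$ are optimal, and whether $c_{\ell,4}\to0$ as $\ell\to\infty$.

Luo, Ma and Yang [6] reported in 2023 that Toft's constants had never been improved, and I know of no later improvement for $k=4,5$. Improving a bound of Stiebitz [9], they proved $f_4(n)<0.164n^2$ for large $n$. They also raised the problem of showing that $f_4(n)<f_5(n)$ for large $n$. The best previous upper bound I know for $c_5$ is Mantel's bound $\frac14$.

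### New results

**Theorem 1.**

(a) $c_4\ge\frac1{14}$ and $c_5\ge\frac17$.

(b) For every odd $\ell\ge 3$, we have $c_{\ell,4}\ge\frac1{16}$ and $c_{\ell,5}\ge\frac18$.

(c) As $n\to\infty$, we have $f_4(n)\ge(\frac1{14}-o(1))n^2$ and $f_5(n)\ge(\frac17-o(1))n^2$.

**Theorem 2.** $f_4(n)\le(\frac9{64}+o(1))n^2$. In particular, $c_4\le\frac9{64}<0.141$.

**Theorem 3.** $c_5\le\frac{50}{217}<0.231$.

Theorem 1 answers both of Pegden's questions in the negative. Theorems 2 and 3 show that his equality $c_{\ell,k}=\frac14$ holds exactly when $k\ge6$. Since $\frac9{64}<\frac17$, we also solve the problem of Luo, Ma and Yang.

**Corollary 4.** $f_4(n)<f_5(n)$ for all sufficiently large $n$.

The exact values of $c_4$ and $c_5$ remain open.

### Method

We build a graph that is not $(k-1)$-colourable but becomes so when any one of many specified edges is deleted. Every $k$-critical subgraph then contains all the specified edges.

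As in Pegden's Zykov-type construction, a $t\times t$ grid of vertices is controlled by $O(t)$ row and column vertices. In Toft's graph, each vertex of the dense bipartite part has its own auxiliary neighbour. For $k=4$, we let two vertices on opposite sides share that neighbour, at the price of replacing part of the complete bipartite graph by a half graph. For $k=5$, we put a complete bipartite graph on the auxiliary vertices themselves.

In Sections 2–4 the set of colours is $Q=\{0,\dots,q-1\}$, where $q=k-1\ge3$.

## 2. A small controlling graph

The next lemma is a linear-size variant of Müller's theorem [7] on prescribing the colourings of a graph of large girth. Its proof uses standard colouring gadgets.

**Lemma 5.** Fix $q,\ell,s$ and a nonempty set $\mathcal M$ of tuples $(S_1,\dots,S_s)$, where $S_i\subseteq Q$ and $1\le|S_i|\le2$. For every $t\ge2$ there is a graph $D$ with $O(t)$ vertices, containing disjoint $t$-sets $T_1,\dots,T_s$ of *terminals*, with the following properties.

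1. $D$ has no cycle of length at most $\ell$, and distinct terminals are at distance greater than $\ell$.
2. Every proper $q$-colouring $\varphi$ of $D$ satisfies $(\varphi(T_1),\dots,\varphi(T_s))\in\mathcal M$ after a permutation of the colours.
3. Every colouring $\varphi$ of the terminals with $(\varphi(T_1),\dots,\varphi(T_s))\in\mathcal M$ extends to a proper $q$-colouring of $D$.

*Proof.* We first obtain properties 2 and 3. Start with the terminals and a clique $p_0,\dots,p_{q-1}$, and name the colours so that $p_c$ has colour $c$. We can restrict a new vertex to any list of colours by joining it to suitable vertices of this clique.

Given vertices $x_1,\dots,x_r$ and colours $c_1,\dots,c_r$, we can impose exactly the condition
$$\varphi(x_i)\ne c_i\quad\text{for at least one }i \tag{1}$$
using $O(r)$ new vertices and edges, as follows. By repeating pairs $(x_i,c_i)$, assume that $r$ is odd and at least 3. If $c_i=0$, put $x_i'=x_i$. Otherwise let $x_i'$ be a new neighbour of $x_i$ with list $\{0,c_i\}$. Then $x_i'$ must have colour 0 if $\varphi(x_i)=c_i$, and it can have a nonzero colour otherwise.

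Add a cycle $z_1\dots z_r$ with lists $\{0,1,2\}$, and join $z_i$ to $x_i'$. If all $x_i'$ have colour 0, this odd cycle cannot be coloured. If some $x_i'$ has a nonzero colour, give $z_i$ colour 0 and colour the remaining path with 1 and 2. This realises (1).

Now add a vertex $y_M$ with list $\{0,1\}$ for each $M\in\mathcal M$, and require that some $y_M$ has nonzero colour. For each $M=(S_1,\dots,S_s)$ and each $i$, impose these further conditions of the form (1):

- for all $x\in T_i$ and $c\notin S_i$: either $\varphi(y_M)\ne1$ or $\varphi(x)\ne c$;
- if $|S_i|=2$, for each $c\in S_i$: either $\varphi(y_M)\ne1$ or some $x\in T_i$ has $\varphi(x)\ne c$.

These conditions say precisely that $\varphi(y_M)=1$ implies $\varphi(T_i)=S_i$ for all $i$. This gives property 2. For property 3, give the appropriate $y_M$ colour 1 and all the others colour 0. The resulting graph $D_0$ has $O(t)$ vertices and edges.

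By Erdős [3], there are graphs of arbitrarily large girth and chromatic number. We may therefore fix a $(q+1)$-critical graph $J$ of girth greater than $\ell+1$. Delete an edge $uv$ of $J$ and attach a pendant vertex $v'$ to $v$. Call the result a *link* with ends $u,v'$.

The graph $J-uv$ is $q$-colourable, and each of its $q$-colourings gives $u$ and $v$ the same colour. Hence a colouring of the ends of a link extends to the link exactly when their colours differ. The ends are at distance greater than $\ell$. Replacing each edge of $D_0$ by a separate link preserves properties 2 and 3 and gives property 1. ∎

## 3. From finite templates to critical graphs

A *template* is a finite graph $H$ whose vertex set is partitioned into *cells*. An edge is *thin* if it lies inside a cell, and *thick* otherwise.

A *test* for a thick edge $uv$ consists of:

- a nonempty list $L(x)\subseteq Q$ for every vertex $x$ of $H$;
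- for each $x\in\{u,v\}$, a *gate* $g_x$ in the cell of $x$ (possibly $g_x=x$) and a *trigger colour* $\gamma_x\in L(g_x)$.

An *$L$-colouring* is a proper colouring from these lists. We require four conditions.

**(T1)** The two gates have lists of size 3. All other lists have size at most 2.

**(T2)** $L(u)\cap L(v)=\{0\}$. The ends of every other thick edge have disjoint lists.

**(T3)** Every cell has an $L$-colouring.

**(T4)** For each $x\in\{u,v\}$ and each $c\in L(g_x)$, the cell of $x$ has an $L$-colouring giving $g_x$ colour $c$. If $c=\gamma_x$, every such colouring gives $x$ colour 0. If $c\ne\gamma_x$, some such colouring gives $x$ a nonzero colour.

**Lemma 6.** Let $H$ be a template with $h$ vertices, $\theta\ge1$ thick edges, and no odd cycle of length at most $\ell$. Suppose that every thick edge has a test with $q$ colours. Then for every $t\ge2$ there is a $(q+1)$-critical graph with no odd cycle of length at most $\ell$, at most $ht^2+O(t)$ vertices, and at least $\theta t^4$ edges. In particular,
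$$c_{\ell,q+1}\ge\theta/h^2.$$

*Proof.* **Construction.** Replace each vertex $x$ of $H$ by an independent set
$$V_x=\{(x,i,j):1\le i,j\le t\}.$$
For a thin edge $xy$, join $(x,i,j)$ to $(y,i,j)$ for all $i,j$. Thus there is one copy of each cell at each position $(i,j)$. For a thick edge $xy$, join $V_x$ completely to $V_y$. Call the $\theta t^4$ edges of this second kind thick as well.

For each $x$, take $q-1$ sets of terminals $T_{x,1},\dots,T_{x,q-1}$, each indexed by $1,\dots,t$. Join $(x,i,j)$ to the $i$th vertex of $T_{x,1}$ and to the $j$th vertex of each of $T_{x,2},\dots,T_{x,q-1}$.

Fix one test for each thick edge of $H$. Each test assigns colour sets to the terminal sets as follows.

- If $x$ is not a gate, assign to its $q-1$ terminal sets singletons whose union is $Q\setminus L(x)$.
- If $x$ is a gate with list $\{\alpha,\beta,\gamma\}$ and trigger $\gamma$, assign $\{\alpha,\gamma\}$ to $T_{x,1}$ and $\{\beta,\gamma\}$ to $T_{x,2}$. Assign the $q-3$ colours outside $L(x)$, as singletons, to its other terminal sets.

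Let $\mathcal M$ be the set of tuples so obtained, and attach the graph $D$ of Lemma 5 at the terminals. The resulting graph $G$ has $ht^2+O(t)$ vertices.

**$G$ is not $q$-colourable.** Suppose it has a proper $q$-colouring. After permuting colours, the terminals follow the tuple of the test for some thick edge $uv$. Every vertex of every $V_x$ then has a colour in $L(x)$.

For the gate $g_u$, choose $i$ and $j$ so that the $i$th vertex of $T_{g_u,1}$ has colour $\alpha$ and the $j$th vertex of $T_{g_u,2}$ has colour $\beta$. Then $(g_u,i,j)$ has the trigger colour, so $(u,i,j)$ has colour 0 by (T4). In the same way, some vertex of $V_v$ has colour 0. These two vertices are adjacent, a contradiction.

**$G-e$ is $q$-colourable for each thick edge $e$.** Let $e$ join $(u,i,j)$ to $(v,i',j')$, and use the test for $uv$. Give each terminal set that is assigned a singleton its one colour.

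For the gate $g_u$, colour the $i$th vertex of $T_{g_u,1}$ with $\alpha$, the $j$th vertex of $T_{g_u,2}$ with $\beta$, and all other vertices of these two sets with the trigger colour. Treat $g_v$ in the same way, using $(i',j')$. By Lemma 5, this colouring extends to $D$.

The trigger colour is available at $(g_u,i,j)$. At every other vertex of $V_{g_u}$, either $\alpha$ or $\beta$ is available. If $x$ is not a gate, all of $L(x)$ is available throughout $V_x$. By (T4), we can therefore $L$-colour the copies of the cell of $u$ so that $(u,i,j)$ is the only vertex of $V_u$ with colour 0. Do the same for $v$, and colour the copies of all other cells using (T3). By (T2), the only monochromatic edge is $e$.

**Odd cycles.** A cycle that uses an edge of $D$ either lies in $D$ or contains a path in $D$ between distinct terminals. In both cases its length exceeds $\ell$.

The remaining edges of $G$ form a graph that maps homomorphically to $H$ with a pendant vertex attached at each vertex: map $V_x$ to $x$, and map the terminals belonging to $x$ to the pendant vertex at $x$. So these edges contain no odd cycle of length at most $\ell$ either.

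Finally, take a minimal subgraph of $G$ that is not $q$-colourable. It is $(q+1)$-critical. It contains every thick edge $e$, because $G-e$ is $q$-colourable. ∎

## 4. Proof of Theorem 1

### The bound $c_4\ge\frac1{14}$

Let $q=3$, fix $r\ge1$, and take cells numbered $1,\dots,3r$. Cell $i$ contains a vertex $w_i$, a vertex $a_i$ if $i\le2r$, and a vertex $b_i$ if $i>r$. Whenever the vertices exist, include

- the thin edges $w_ia_i$ and $w_ib_i$;
- the thick edges $a_ib_j$ for $i<j$.

The thick edges form a bipartite graph, and $a_i$ is not adjacent to $b_i$. So the template is triangle-free. It has $7r$ vertices, and its number of thick edges is
$$4r^2-\binom{r+1}2=\frac{7r^2-r}2.$$

To test $a_ib_j$, use the gate $w_i$ with trigger 1, the gate $w_j$ with trigger 2, and these lists:

| | $a$ | $w$ | $b$ |
|---|---|---|---|
| cells $i$ and $j$ | $\{0,1\}$ | $\{0,1,2\}$ | $\{0,2\}$ |
| other cells | $\{1\}$ | $\{0\}$ | $\{2\}$ |

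Condition (T1) is clear. A thick edge whose lists intersect must join cells $i$ and $j$. Since $a_jb_i$ is not an edge, (T2) holds.

Colour 1 on $w_i$ forces colour 0 on $a_i$, and colour 2 on $w_j$ forces colour 0 on $b_j$. The colourings required by (T3) and (T4) are
$$(a,w,b)=(1,0,2),\quad(0,1,2),\quad(1,2,0),$$
restricted to the vertices present in the cell. Lemma 6 gives
$$c_4\ge\frac{7r^2-r}{98r^2}=\frac1{14}-\frac1{98r}.$$
Now let $r\to\infty$.

### The bound $c_5\ge\frac17$

Let $q=4$. Take the cells
$$\{a_1\},\quad\{a_2\},\quad\{a_3\},\quad\{b_1,w_1\},\quad\{b_2,w_2\}.$$
The thin edges are $b_1w_1$ and $b_2w_2$. The thick edges are the six edges $a_ib_j$ and the edge $w_1w_2$. This template is triangle-free, with seven vertices and seven thick edges.

By symmetry, two tests suffice. The gates are the vertices with lists of size 3, and their triggers are underlined.

| edge | $a_1$ | $a_2,a_3$ | $b_1$ | $w_1$ | $b_2$ | $w_2$ |
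|---|---|---|---|---|---|---|
| $a_1b_1$ | $\{\underline0,1,3\}$ | $\{1\}$ | $\{0,2\}$ | $\{1,\underline2,3\}$ | $\{2\}$ | $\{0\}$ |
| $w_1w_2$ | $\{3\}$ | $\{3\}$ | $\{0,\underline1,2\}$ | $\{0,1\}$ | $\{0,1,\underline2\}$ | $\{0,2\}$ |

Conditions (T1)–(T3) can be read from the table. In the first test, $a_1$ is its own gate with trigger 0, so (T4) holds for it. Every other end of a tested edge is adjacent to its gate and has list $\{0,\gamma\}$, where $\gamma$ is that gate's trigger. So (T4) holds for these ends too. Lemma 6 gives $c_5\ge7/49=1/7$, which completes part (a).

### Arbitrary odd girth

In the first template with $r=1$, keep only $w_1,a_1,b_3,w_3$. This leaves a path with four vertices and one thick edge.

In the second template, keep only $a_1,a_2,b_1,w_1$. This leaves a star with four vertices and two thick edges.

The tests above restrict to tests for these smaller templates. Both are trees, so Lemma 6 applies for every $\ell$. It gives $c_{\ell,4}\ge\frac1{16}$ and $c_{\ell,5}\ge\frac2{16}$, proving (b).

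### Every large order

We use two classical facts, valid for $k\ge4$ (see [5, 10]). There are $k$-critical graphs of every order at least $k+2$. Also, the Hajós sum of two $k$-critical graphs with $n_1,n_2$ vertices and $e_1,e_2$ edges is $k$-critical, with $n_1+n_2-1$ vertices and $e_1+e_2-1$ edges.

Fix a template as in Lemma 6. For large $n$, choose $t=\sqrt{n/h}-O(1)$ so that the graph given by that lemma has at most $n-k-1$ vertices. One Hajós sum brings its order to exactly $n$ without decreasing its number of edges. Hence $f_k(n)\ge(\theta/h^2-o(1))n^2$, and (c) follows from the templates used for (a). ∎

## 5. Proof of Theorem 2

We charge edges to pairs of vertices by means of private neighbours, which also underlie the key lemma of [6]. The gain comes from showing that a pair can rarely be used efficiently in both directions.

Let $G$ be 4-critical on $n$ vertices, and put $C=32/9$, so that $2\sqrt{2C}=16/3$. Fix a small $\eta>0$, put $\varepsilon=\eta^2/10$, and let $n$ be sufficiently large. The constants in $O(\eta)$ terms are absolute.

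### The reduced graph

Szemerédi's regularity lemma (see [2]) gives $K$ disjoint *clusters* of equal size $m$, where $1/\varepsilon\le K\le K_0(\varepsilon)$. They cover all but at most $\varepsilon n$ vertices, and all but at most $\varepsilon K^2$ pairs of clusters are $\varepsilon$-regular.

Let $R$ be the graph on the clusters whose edges are the regular pairs $AB$ of density $d(A,B)\ge\eta$. Unless stated otherwise, sums over pairs of clusters are over ordered pairs. Then
$$2e(G)\le m^2\sum_{AB\in R}d(A,B)+O(\eta)n^2. \tag{2}$$

We repeatedly use the following standard property. If $AB\in R$ and $Y\subseteq B$ has size at least $\varepsilon m$, then all but fewer than $\varepsilon m$ vertices of $A$ have at least $(d(A,B)-\varepsilon)|Y|$ neighbours in $Y$. In particular, there is an edge between any subsets of $A$ and $B$ of size at least $\varepsilon m$.

**Claim 1.** If $A$ is not isolated in $R$, the ends of any edge $xy$ of $G$ have fewer than $\varepsilon m$ common neighbours in $A$. Moreover, $R$ is triangle-free.

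*Proof.* If the first statement fails, regularity gives two common neighbours $u,u'$ of $x,y$ that have a common neighbour $z\notin\{x,y\}$. Any 3-colouring $\varphi$ of $G-uz$ has $\varphi(u)=\varphi(u')\ne\varphi(z)$. It is therefore a proper colouring of $G$, which is impossible.

If $A,B,Z$ form a triangle in $R$, regularity gives an edge between $B$ and $Z$ whose ends have at least $(\eta-\varepsilon)^2m\ge\varepsilon m$ common neighbours in $A$. This contradicts the first statement. ∎

### Charging the heavy edges

Call an ordered edge $(a,b)\in A\times B$ *heavy* if $AB\in R$, $d=d(A,B)>9/16$, and
$$|N(a)\cap B|,\ |N(b)\cap A|\ge(d-\varepsilon)m.$$
Give it the weight $C-2/d$, which lies in $(0,14/9]$. For such a pair of clusters, at least $(d-2\varepsilon)m^2$ ordered edges in $A\times B$ are heavy. Their total weight is at least $(Cd-2-O(\eta))m^2$.

For each heavy $(a,b)\in A\times B$, fix a 3-colouring of $G-ab$. The vertices $a,b$ have the same colour, which we call 0. The sets $(N(b)\cap A)\setminus\{a\}$ and $(N(a)\cap B)\setminus\{b\}$ use only the other two colours. Name these so that colour 1 covers at least half of the first set.

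By regularity, fewer than $\varepsilon m$ vertices of $B$ have colour 1. So at least $\varepsilon m$ vertices of $B$ have colour 2, and hence fewer than $\varepsilon m$ vertices of $A$ have colour 2. Consequently,
$$\text{more than half of }A\text{ has colour }1. \tag{3}$$
It follows that
$$\text{every }b'\in N(a)\setminus\{b\}\text{ with }|N(b')\cap A|>m/2\text{ has colour }2. \tag{4}$$

The vertex $b$ has a neighbour of colour 2, since otherwise we could recolour $b$ and properly colour $G$. Choose one such neighbour $w$. Say that the ordered pair $(a,w)$ *carries* $(a,b)$, and write $\mu(a,w)=b$. By (4),
$$b\text{ is the only common neighbour of }a,w\text{ with more than }m/2\text{ neighbours in }A. \tag{5}$$
Thus each ordered pair carries at most one heavy edge, and $\mu$ is well defined on the carrying pairs.

Let $m^2F(A,W)$ be the total weight carried by pairs in $A\times W$. At most $\varepsilon n^2$ carrying pairs have their second vertex outside the clusters. Writing $x_+=\max(x,0)$, we get
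$$\sum_{AB\in R}\bigl(Cd(A,B)-2\bigr)_+\le\sum_{A,W}F(A,W)+O(\eta)K^2. \tag{6}$$

**Claim 2.** If $A$ and $W$, possibly equal, have a common neighbour $Z$ in $R$, then $F(A,W)=O(\eta)$.

*Proof.* All but at most $2\varepsilon m^2$ pairs $(a,w)\in A\times W$ have at least $(\eta-\varepsilon)^2m>\varepsilon m+1$ common neighbours in $Z$. If such a pair carried $(a,b)$, all these common neighbours other than $b$ would have colour 1. Together with (3), this contradicts the regularity of $AZ$. ∎

**Claim 3.** If $AW\in R$, then $\min\{Cd(A,W),2\}+F(A,W)\le2+O(\eta)$.

*Proof.* Put $\delta=d(A,W)$. Ignore the vertices of $W$ with fewer than $(\delta-\varepsilon)m$ neighbours in $A$. They contribute only $O(\eta)$ to $F(A,W)$. If no carrying pair remains, we are done.

Otherwise choose a remaining pair $(a,w)$ of largest weight $C-2/d$. Claim 1, applied to the edge between $w$ and $\mu(a,w)$, gives $\delta+d\le1+3\varepsilon$. Hence
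$$C\delta+F(A,W)\le 2C-Cd-\frac2d+O(\eta)\le2C-2\sqrt{2C}+O(\eta)=\frac{16}9+O(\eta).\qquad∎$$

**Claim 4.** If distinct clusters $A,W$ are nonadjacent and have no common neighbour in $R$, then $F(A,W)+F(W,A)\le2+O(\eta)$.

*Proof.* Call a carrying pair $(a,w)\in A\times W$ *popular* if at least $\eta m$ vertices $x\in A$ satisfy $\mu(x,w)=\mu(a,w)$. Define popularity in $W\times A$ symmetrically.

*Unpopular pairs.* Fix $w\in W$. If there are unpopular carrying pairs $(a,w)$ with $a\in A$, choose one of largest weight $C-2/d$, and let $b=\mu(a,w)$. By (5), every carrying pair $(x,w)$ with $x\in N(b)\cap A$ has $\mu(x,w)=b$. There are fewer than $\eta m$ such pairs. Also $|A\setminus N(b)|\le(1-d+\varepsilon)m$.

The unpopular pairs in $A\times\{w\}$ therefore carry total weight at most
$$\bigl((C-2/d)(1-d)+O(\eta)\bigr)m\le\bigl(C+2-2\sqrt{2C}+O(\eta)\bigr)m=\bigl(\tfrac29+O(\eta)\bigr)m.$$
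So unpopular pairs contribute at most $\frac49+O(\eta)$ to $F(A,W)+F(W,A)$.

*Popular pairs.* We show that only $o(m^2)$ pairs $(a,w)\in A\times W$ have both $(a,w)$ and $(w,a)$ popular.

For each $w\in W$, the function $\mu(\cdot,w)$ takes at most $1/\eta$ values on popular pairs in $A\times\{w\}$. Number these values. Do the same for $\mu(\cdot,a)$ on $W\times\{a\}$, for each $a\in A$. Label each doubly popular pair $(a,w)$ by the numbers of $\mu(a,w)$ and $\mu(w,a)$. There are at most $\eta^{-2}$ labels.

Suppose that all four pairs in $\{a,a'\}\times\{w,w'\}$ have the same label, where $a\ne a'$ and $w\ne w'$. We can then write
$$b=\mu(a,w)=\mu(a',w),\qquad b'=\mu(a,w')=\mu(a',w'),$$
$$z=\mu(w,a)=\mu(w',a),\qquad z'=\mu(w,a')=\mu(w',a').$$
We have $b\ne b'$, because only one pair carries $(a,b)$. The cluster of $b$ is adjacent to $A$, and the clusters of $z,z'$ are adjacent to $W$. So the hypothesis on $A,W$ gives $b\notin\{z,z',w,w'\}$.

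Consider the colouring fixed for $(a,b)$. Its only monochromatic edge is $ab$. The vertices $a,b$ have colour 0, the vertex $w$ has colour 2, and $b'$ has colour 2 by (4). Therefore:

- $a'$, which is adjacent to $b$ and $b'$, has colour 1;
- $z$, which is adjacent to $a$ and $w$, has colour 1;
- $z'$, which is adjacent to $a'$ and $w$, has colour 0.

Now $w'$ is adjacent to $z',z,b'$, which have all three colours. This is a contradiction.

Each label class is thus a bipartite graph without 4-cycles, and so has $O(m^{3/2})$ pairs. It follows that there are at most $(1+o(1))m^2$ popular pairs in the two directions together. Each carries weight at most $\frac{14}9$. Since $\frac{14}9+\frac49=2$, the claim follows. ∎

### Counting pairs of clusters

Let $P_1$ be the number of ordered pairs of clusters, possibly equal, with a common neighbour in $R$. Let $P_2$ be the number of ordered adjacent pairs, and let $P_3$ count the remaining ordered pairs. Since $R$ is triangle-free, $P_1+P_2+P_3=K^2$.

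A non-isolated cluster $A$ shares a neighbour with at least $\frac1{\deg A}\sum_{B\sim A}\deg B$ clusters. Hence, summing over unordered edges,
$$P_1\ge\sum_{\{A,B\}\in E(R)}\left(\frac{\deg B}{\deg A}+\frac{\deg A}{\deg B}\right)\ge P_2.$$

If $A$ is isolated, then $F(A,A)=0$. Write $Cd=\min\{Cd,2\}+(Cd-2)_+$ and apply (6) and Claims 2–4. This gives
$$C\sum_{AB\in R}d(A,B)\le2P_2+P_3+O(\eta)K^2\le(1+O(\eta))K^2.$$
By (2), $e(G)\le(\frac1{2C}+O(\eta))n^2=(\frac9{64}+O(\eta))n^2$. Since $\eta$ was arbitrary, Theorem 2 follows. ∎

## 6. Proof of Theorem 3

The main step is a dimension count. Linear algebra has been used before to count cliques in critical graphs; see [4, 9].

**Lemma 7.** Let $G$ be 5-critical, and let $A,B$ be disjoint nonempty independent sets. Suppose that each vertex of $A$ has more than $\frac34|B|+1$ neighbours in $B$, and each vertex of $B$ has more than $\frac34|A|+1$ neighbours in $A$. Put $Z=V(G)\setminus(A\cup B)$ and $z=|Z|$. Then
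$$e(A,B)\le|A||B|-(|A|-z)_+(|B|-z)_+.$$

*Proof.* Let $\mathcal X$ be the space of real $A\times B$ matrices $X$ such that
$$\mathbf 1_{N(u)\cap A}^{\mathsf T}X=0\quad\text{and}\quad X\mathbf 1_{N(u)\cap B}=0\qquad\text{for all }u\in Z.$$
This is the tensor product of subspaces of $\mathbb R^A$ and $\mathbb R^B$, each of codimension at most $z$. So $\dim\mathcal X\ge(|A|-z)_+(|B|-z)_+$. The matrices supported on the edges between $A$ and $B$ form a space of dimension $e(A,B)$. It suffices to show that any $X$ in both spaces is zero.

Fix an edge $ab$ with $a\in A$ and $b\in B$. Take a 4-colouring of $G-ab$, with $a,b$ coloured 0. By the degree assumptions, a most frequent colour on $A$ is absent from $B$, and a most frequent colour on $B$ is absent from $A$. These colours are distinct and nonzero. Call them 1 and 2 respectively.

Since neither $a$ nor $b$ can be recoloured, $a$ has a neighbour $u$ of colour 1 and $b$ has a neighbour $v$ of colour 2. Both $u$ and $v$ lie in $Z$. The sets $S=N(u)\cap A$ and $T=N(v)\cap B$ use only colours 0 and 3. Split them by colour as $S_0\cup S_3$ and $T_0\cup T_3$.

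The only edge between $S_0$ and $T_0$ is $ab$, and there is no edge between $S_3$ and $T_3$. Writing $X(I,J)$ for the sum of the entries in $I\times J$, we obtain
$$0=X(S_0,T)-X(S,T_3)=X(S_0,T_0)-X(S_3,T_3)=X_{ab}.$$
Thus $X=0$. ∎

Now let $G$ be triangle-free and 5-critical on $n$ vertices. Repeatedly delete a vertex of degree at most $\frac37s+1$, where $s$ is the current number of vertices, for as long as one exists. Suppose that $N=xn$ vertices remain. We have deleted at most
$$\tfrac3{14}(1-x^2)n^2+O(n)$$
edges.

If $x\le\frac23$, Mantel's theorem gives
$$\frac{e(G)}{n^2}\le\frac3{14}+\frac{x^2}{28}+o(1)\le\frac3{14}+\frac1{63}+o(1).$$
This suffices, since $\frac{50}{217}=\frac3{14}+\frac1{62}$.

Suppose that $x>\frac23$. The Andrásfai–Erdős–Sós theorem [1] states that a triangle-free graph on $N$ vertices with minimum degree greater than $2N/5$ is bipartite. The remaining graph has minimum degree greater than $\frac37N+1$, so it has a bipartition $A,B$. Both classes have more than $\frac37N$ vertices, and hence fewer than $\frac47N$. Therefore Lemma 7 applies, with $z=n-N<N/2$.

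If both classes have size at least $z$, the lemma gives $e(A,B)\le z(N-z)$. If one class has size less than $z$, then $e(A,B)\le|A||B|\le z(N-z)$ directly. In either case,
$$\frac{e(G)}{n^2}\le\frac3{14}(1-x^2)+(1-x)(2x-1)+o(1).$$
The quadratic on the right attains its maximum $\frac{50}{217}$ at $x=\frac{21}{31}$. This proves Theorem 3. ∎

## References

[1] B. Andrásfai, P. Erdős and V. T. Sós, On the connection between chromatic number, maximal clique and minimal degree of a graph, *Discrete Math.* 8 (1974), 205–218.

[2] R. Diestel, *Graph Theory*, 5th ed., Springer, 2017, Chapter 7.

[3] P. Erdős, Graph theory and probability, *Canad. J. Math.* 11 (1959), 34–38.

[4] J. Gao and J. Ma, Tight bounds towards a conjecture of Gallai, *Combinatorica* 43 (2023).

[5] T. R. Jensen and B. Toft, *Graph Coloring Problems*, Wiley, 1995.

[6] C. Luo, J. Ma and T. Yang, On the maximum number of edges in $k$-critical graphs, *Combin. Probab. Comput.* 32 (2023); arXiv:2301.01656.

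[7] V. Müller, On colorings of graphs without short cycles, *Discrete Math.* 26 (1979), 165–176.

[8] W. Pegden, Critical graphs without triangles: an optimum density construction, *Combinatorica* 33 (2013), 495–512; arXiv:1101.4417.

[9] M. Stiebitz, Subgraphs of colour-critical graphs, *Combinatorica* 7 (1987), 303–312.

[10] B. Toft, On the maximal number of edges of critical $k$-chromatic graphs, *Studia Sci. Math. Hungar.* 5 (1970), 461–470.
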